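\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage{fullpage}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\ii}{\mathrm i}
\newcommand{\be}{\mathbf e}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{A Hamilton-Jacobi approach to invasion fronts without a comparison principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

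\begin{abstract}
We consider parabolic equations and systems of any order in slowly varying media. The main examples are the Swift-Hohenberg and complex Ginzburg-Landau equations, which have no comparison principle. We show that the thin-front limit of Freidlin and of Evans and Souganidis persists for almost every smooth medium. The invasion of an unstable state is located by an optimal control problem, whose Hamiltonian is the spectral bound of the linearization in exponentially weighted spaces.

For bounded solutions of scalar equations with a dissipative nonlinearity, we identify the limit exactly, in any dimension and with no smallness assumption. For general systems and nonlinearities, we show that the front is never behind the one given by the control problem. An example shows that ``almost every'' cannot be replaced by ``every.''
\end{abstract}

\maketitle

\section{Introduction}

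\subsection{The model and main questions}

In \cite{HL}, Henderson and Lam study the road-field model of \cite{BRR} through a thin-front limit. They show that the logarithm of the rescaled density converges to the solution of a Hamilton-Jacobi obstacle problem, and they read off the front from the optimal paths of the associated control problem. The method goes back to Freidlin \cite{Freidlin} and to Evans and Souganidis \cite{ES}; see also \cite{BES,FL,MS} and the survey \cite{LWY}. Its strength is that it needs no traveling wave, so that dimension, geometry and heterogeneity cost very little. Its limitation is that it rests on positivity. One takes the logarithm of a positive solution and passes to the limit by the maximum principle.

Many invasion fronts have no such structure. Two basic examples are the Swift-Hohenberg equation
\begin{equation}\label{e.SH}
 \eps u_t=-(1+\eps^2\Delta)^2u+r(t,x)u-u^3
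\end{equation}
and the complex Ginzburg-Landau equation
\begin{equation}\label{e.CGL}
 \eps u_t=\eps^2\big(a(t,x)+\ii b(t,x)\big)\Delta u+r(t,x)u-(1+\ii\beta)|u|^2u.
\end{equation}
Here $\eps$ is the ratio of the width of the front to the scale of the medium. Solutions oscillate ahead of the front, and behind it they form patterns that may be chaotic. We treat these equations as special cases of the system
\begin{equation}\label{e.main}
 \eps u^\eps_t=\sum_{|\alpha|\le 2m}A_\alpha(t,x)(\eps\nabla)^\alpha u^\eps+\sigma_\eps\eta(t,x)u^\eps+N(t,x,u^\eps)
 \qquad\text{in }(0,\infty)\times\R^d.
\end{equation}
The unknown takes values in $\K^n$, with $\K=\R$ or $\C$, and $\sigma_\eps\eta$ is a small, smooth perturbation of the growth rate. The main question is whether optimal paths still locate the front.

With constant coefficients, the speed is predicted by the marginal stability criterion \cite{DeeLanger,vS}. Upper bounds were proved by Collet and Eckmann \cite{CE}; see also \cite{ESvS}. Selection theorems are known for open classes of initial data, under spectral hypotheses on a given front \cite{AS,ACdR}. We refer to \cite{AHS} for a recent review. Slowly varying parameters in \eqref{e.CGL} are studied in one dimension in \cite{AGGHS,GKPR}, largely by linearized analysis and numerics. We are not aware of a thin-front limit for an equation like \eqref{e.SH} or \eqref{e.CGL} in a heterogeneous medium. The difficulty is the lower bound. There are no subsolutions, and cancellation can erase the part of the solution that would drive the front.

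Our answer has three parts.
\begin{itemize}
\item For scalar equations with a dissipative nonlinearity, and for almost every medium, the thin-front limit exists and is given by a control formula. For example, the fronts of \eqref{e.CGL} follow the same law as those of the Fisher-KPP equation with diffusivity $a+b^2/a$.
\item For any system and any nonlinearity, the control formula gives a lower bound on the invaded region. Nothing is assumed about the dynamics behind the front except that the solution is bounded.
\item Exceptional media exist. In these, a perturbation smaller than every power of $\eps$ moves the front by a distance of order one.
\end{itemize}

\subsection{Statement of main results}

\subsubsection{The medium and the standing assumptions}

Write $z=(t,x)$. Fix a nonnegative $\chi\in C_c^\infty((0,1)^{1+d})$ with $\chi\not\equiv0$. For each dyadic cube $Q=z_Q+[0,2^{-j}]^{1+d}$ of generation $j=j(Q)\ge0$, let $\chi_Q(z)=\chi(2^j(z-z_Q))$. We set
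\begin{equation}\label{e.eta}
 \eta=\sum_Q2^{-j(Q)^2}\,\omega_Q\,\chi_Q,
\end{equation}
where the $\omega_Q$ are real $n\times n$ matrices whose entries are all independent and uniform in $[-1,1]$. Every derivative of $\eta$ is bounded, uniformly in $\omega=(\omega_Q)$. The amplitude is any deterministic family with
\begin{equation}\label{e.sigma}
 e^{-|\log\eps|^2}\le\sigma_\eps\le1
 \qquad\text{and}\qquad \sigma_\eps\to\sigma\in[0,1].
\end{equation}

This covers two situations. If $\sigma_\eps\equiv\sigma>0$, the medium is smooth and independent of $\eps$. Since $A_0$ is arbitrary, ``almost every $\omega$'' then means ``almost every medium,'' in the spirit of prevalence \cite{HSY}. If $\sigma=0$, the perturbation may be smaller than every power of $\eps$, and the limit depends only on the unperturbed coefficients.

Let $A(z,\zeta)=\sum A_\alpha(z)\zeta^\alpha$. We assume the following throughout.
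\begin{enumerate}[({A}1)]
\item The matrices $A_\alpha\in C^\infty(\R^{1+d};\K^{n\times n})$ are bounded with all their derivatives, and
\[
 \Re\sum_{|\alpha|=2m}\langle A_\alpha(z)(\ii\xi)^\alpha\be,\be\rangle\le-c|\xi|^{2m}|\be|^2
 \qquad\text{for }\xi\in\R^d,\ \be\in\C^n.
\]
\item $N$ is continuous and $N(z,0)=0$. For each $M$, we have $|N(z,u)-N(z,u')|\le C_M(|u|+|u'|)|u-u'|$ whenever $|u|,|u'|\le M$.
\item The initial data $u_0^\eps$ are deterministic, and $(\eps\nabla)^\alpha u_0^\eps$ is uniformly bounded for $|\alpha|\le2m$. They are supported within distance $o(1)$ of a closed set $G\ne\emptyset$. For each $x_0$ in a dense subset of $G$, there are $x_\eps\to x_0$ with $\liminf|u_0^\eps(x_\eps)|>0$.
\item The solution is global and $|u^\eps|\le M$, with $M$ independent of $\eps$ and $\omega$.
\end{enumerate}
For a nonzero $u_0\in C_c^\infty$, assumption (A3) covers both $u_0^\eps=u_0$, with $G=\operatorname{supp}u_0$, and $u_0^\eps=u_0(\cdot/\eps)$, with $G=\{0\}$. In Appendix~\ref{s.app} we verify (A4) for a class of nonlinearities in every dimension. This class includes \eqref{e.SH} for $d\le3$ and \eqref{e.CGL} for $d\le2$.

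\subsubsection{Finding the correct Hamiltonian}

Suppose that $|u^\eps|\approx e^{-w/\eps}$ and that $\nabla w=p$ at some point. Near that point, $u^\eps$ is a superposition of waves $e^{(\ii\xi-p)\cdot x/\eps}$. Their growth rates depend on the wave number $\xi$, which $w$ does not record. In an order-preserving problem the fastest wave has $\xi=0$, and positivity guarantees that it is present. In general there is no closed equation for $w$.

If, however, the fastest wave were always present, then $w_t+H(z,\nabla w)=0$ would hold ahead of the front, with
\begin{equation}\label{e.H}
 H(z,p)=\max_{\xi\in\R^d}\ \max\big\{\Re\lambda:\ \lambda\text{ is an eigenvalue of }A(z,\ii\xi-p)+\sigma\eta(z)\big\}.
\end{equation}
Boundedness of $u^\eps$ forces $w\ge0$, so we are led to the obstacle problem
\begin{equation}\label{e.HJ}
 \min\{w,\ w_t+H(t,x,\nabla w)\}=0.
\end{equation}
The heart of this paper is that, in almost every medium, the fastest wave is indeed always present.

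\subsubsection{The control formulation and the propagation result}

Let $L(z,v)=\max_p\,[p\cdot v-H(z,p)]$ and $q=2m/(2m-1)$. For $t>0$, define
\begin{equation}\label{e.w}
 w(t,x)=\inf_{\gamma}\ \max_{0\le\tau\le t}\int_\tau^tL(s,\gamma(s),\dot\gamma(s))\,ds,
\end{equation}
where $\gamma$ ranges over the paths in $W^{1,q}(0,t)$ with $\gamma(0)\in G$ and $\gamma(t)=x$. This is the control formula associated with \eqref{e.HJ}; see \cite{ES,FL}. We use only the formula. The maximum over $\tau$ expresses saturation: a path cannot save growth for later use.

Call a sequence $\eps\to0$ \emph{admissible} if some power of it is summable. For example, $1,\frac12,\frac13,\dots$ is admissible, and every sequence tending to zero has an admissible subsequence. Set $k=3n(d+1)+4$. The analogue of the KPP condition is
\begin{equation}\label{e.KPP}
 \Re\langle N(z,u),u\rangle\le0.
\end{equation}

\begin{theorem}\label{t.scalar}
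Suppose that $n=1$ and that \eqref{e.KPP} holds. Fix an admissible sequence $\eps\to0$. Then, for almost every $\omega$, the following hold along this sequence.
\begin{enumerate}[(i)]
\item For every open set $O$ and every compact set $K$ in $(0,\infty)\times\R^d$,
\begin{align}
 \liminf_{\eps\to0}\ \eps\log\sup_O|u^\eps|&\ge-\inf_Ow,\label{e.lower}\\
 \limsup_{\eps\to0}\ \eps\log\sup_K|u^\eps|&\le-\inf_Kw.\label{e.upper}
\end{align}
\item The set $\{w>0\}$ is open, and $u^\eps\to0$ exponentially fast on its compact subsets.
\item If $w(z_0)=0$ and $H(z_0,0)>0$, then, for every neighborhood $O$ of $z_0$ and all small $\eps$,
\[
 \sup_O|u^\eps|>|\log\eps|^{-k}.
\]
\end{enumerate}
\end{theorem}

Thus $\{w=0\}$ is the invaded region. The condition $H(z_0,0)>0$ says that the state $u=0$ is unstable at $z_0$. The suprema in (i) are needed because $u^\eps$ has zeros.

\subsubsection{Systems and general nonlinearities}

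Define $\hat H$ as in \eqref{e.H}, but with the matrix there replaced by its Hermitian part. Let $\hat L$ and $\hat w$ be the corresponding Lagrangian and value function. Then $H\le\hat H$ and $\hat w\le w$.

\begin{theorem}\label{t.system}
Let $n\ge1$ and fix an admissible sequence $\eps\to0$. For almost every $\omega$, the lower bound \eqref{e.lower} and Theorem~\ref{t.scalar}.(iii) hold, with no sign condition on $N$. If \eqref{e.KPP} holds, then \eqref{e.upper} holds for every $\omega$, with $\hat w$ in place of $w$. Consequently, all conclusions of Theorem~\ref{t.scalar} hold whenever \eqref{e.KPP} holds and $H=\hat H$.
\end{theorem}

We have $H=\hat H$ if $n=1$, and also if $\sigma=0$ and the matrices $A(z,\zeta)$ are normal. The first assertion applies, for instance, to any reaction-diffusion system satisfying (A1)--(A4) near a Turing or Hopf unstable equilibrium. Without a condition like \eqref{e.KPP}, one cannot expect a matching upper bound, since fronts may be pushed.

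\subsubsection{The role of the perturbation}

The restriction to almost every medium cannot be removed.

\begin{proposition}\label{p.example}
There are an equation of the form \eqref{e.CGL} in $d=1$, an initial datum $u_0\in C_c^\infty$, and a nonempty open set $O$ with the following properties. The value function \eqref{e.w}, with $\sigma=0$, vanishes on $O$, and $H(\cdot,0)>0$ there. Nevertheless, the solution of the unperturbed equation tends to zero exponentially fast on $O$.
\end{proposition}

We also record what we do not prove. Behind the front we obtain the amplitude $|\log\eps|^{-k}$, and not a constant. The null set depends on the initial data and on the sequence. The coefficients $A_\alpha$ may be independent of time, but our proof needs $\eta$ to depend on time. Finally, the coefficients are smooth, so corridors of fast diffusion are allowed but the roads of zero width in \cite{HL} are not.

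\subsubsection{Ideas of the proof}

Half-relaxed limits \cite{BP} normally require test functions on both sides. Touching $-\eps\log|u^\eps|$ from above tells us nothing here. Touching it from below does, because at such a point $|u^\eps|$ is dominated by an exponential. Barron and Jensen \cite{BJ} discovered that, for convex Hamiltonians, test functions on this one side are enough.

We therefore show that $u^\eps$ cannot touch an exponential that grows more slowly than \eqref{e.H} predicts. To do so, we vary a single coefficient in \eqref{e.eta}, as in Wegner's estimate \cite{Wegner}. The difference of two such solutions is the response to a point source, and it contains the fastest wave. That tiny random perturbations can restore a real phase-space law for non-self-adjoint operators is known from the spectral work of Hager and Sj\"ostrand \cite{HagerSj}. The sensitivity of linear spreading speeds to perturbations is studied in \cite{HS}. The upper bound is a weighted energy estimate, as in \cite{CE}, with a weight built from the control problem.

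\subsection{Organization}

Section~\ref{s.control} derives consequences of the control formulation and proves Proposition~\ref{p.example}. Section~\ref{s.growth} contains the main estimate. Section~\ref{s.lower} turns it into the lower bound on $|u^\eps|$. Section~\ref{s.upper} gives the upper bound and completes the proofs of the theorems. Technical lemmas are proved in Section~\ref{s.technical}, and the appendix concerns (A4).

\subsection{Notation}

We write $\ell=|\log\eps|$, $T=\ell^3$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The Hamiltonian \eqref{e.H} with $\sigma_\eps$ in place of $\sigma$ is denoted by $H^\eps$. Constants $c,C>0$ may change from line to line and never depend on $\eps$.

\section{Consequences of the control formulation}\label{s.control}

We begin with the basic properties of the Hamiltonians. Their proof is postponed to Section~\ref{s.technical}.

\begin{lemma}\label{l.H}
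The following hold uniformly in $\omega$ and $\eps$.
\begin{enumerate}[(i)]
\item Each of $H$, $H^\eps$ and $\hat H$ lies between $c|p|^{2m}-C$ and $C(1+|p|^{2m})$, and the maximum defining it is attained with $|\xi|\le C(1+|p|)$. For bounded $p$, these functions are uniformly continuous and $H^\eps\to H$ uniformly.
\item $\hat H$ is convex in $p$.
\item $L$ and $\hat L$ are continuous and lie between $c|v|^q-C$ and $C(1+|v|^q)$. Moreover,
\[
 |\hat L(z,v)-\hat L(z',v)|\le C|z-z'|(1+|v|^q).
\]
\end{enumerate}
\end{lemma}

\subsection{The Wulff shape}

\begin{corollary}\label{c.wulff}
In Theorem~\ref{t.scalar}, suppose that the $A_\alpha$ are constant and $\sigma=0$. Then the invaded region at time $t$ is $G+t\cW$, where $\cW=\{v:\ v\cdot p\le H(p)\text{ for all }p\}$.
\end{corollary}

\begin{proof}
By Jensen's inequality, the cost in \eqref{e.w} of a path starting at $y$ is at least $\max\{0,tL((x-y)/t)\}$. Equality holds for the straight path. Since $\cW=\{L\le0\}$ and $L$ is coercive, the claim follows.
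\end{proof}

\subsection{The two model equations}

Let $\sigma=0$; otherwise, replace $r$ by $r+\sigma\eta$. For \eqref{e.CGL}, with $\inf a>0$, the real part of the symbol at $\ii\xi-p$ is $a(|p|^2-|\xi|^2)+2b\,\xi\cdot p+r$. It is largest at $\xi=bp/a$. For \eqref{e.SH}, it is $r-(1+|p|^2-|\xi|^2)^2+4(\xi\cdot p)^2$. This is largest when $\xi$ is parallel to $p$ and $|\xi|^2=1+3|p|^2$. We obtain the following.

\begin{corollary}\label{c.models}
Theorem~\ref{t.scalar} applies to \eqref{e.CGL} for $d\le2$ and to \eqref{e.SH} for $d\le3$, once the perturbation $\sigma_\eps\eta u$ is added. The Hamiltonians are, respectively,
\[
 H=\Big(a+\frac{b^2}{a}\Big)|p|^2+r
 \qquad\text{and}\qquad
 H=8|p|^4+4|p|^2+r.
\]
\end{corollary}

The first is a Fisher-KPP Hamiltonian, and it does not involve $\beta$. Hence the geometric optics of the Fisher-KPP equation, including the failure of Huygens' principle \cite{Freidlin,MS}, carries over to \eqref{e.CGL}, however chaotic the wake. For \eqref{e.SH} with constant $r>0$, the set $\cW$ is the ball of radius
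\[
 \min_{p>0}\frac{r+4p^2+8p^4}{p}=\frac{4}{3\sqrt3}\big(2+\sqrt{1+6r}\big)\big(\sqrt{1+6r}-1\big)^{1/2}.
\]
This is the speed predicted by marginal stability \cite{vS}.

\subsection{An exceptional medium}

\begin{proof}[Proof of Proposition~\ref{p.example}]
Take $a=1$ and $\beta=0$. Let $b=b(t)\in C_c^\infty((1,2))$ be nonzero with $\int b=0$. Let $r=r(t)$ be smooth, nondecreasing and constant for large $|t|$, with
\[
 r=0\ \text{ on }[1,2],\qquad \int_0^1r=-2,\qquad\int_2^3r=3.
\]
Let $u_0\ge0$ have support $G=[-1,1]$. Set $D=\dist(x,G)$ and $S(t)=\int_0^t(1+b^2)$, so that $S(3)>3$.

Here $L=v^2/(4(1+b^2))-r$. For $t>2$, consider the path from $G$ to $x$ with speed $(1+b^2)D/S(t)$. Along it, $L$ is nonnegative on $[0,2]$ and nonincreasing on $[2,t]$. Hence the maximum in \eqref{e.w} is attained at $\tau=0$ or $\tau=t$, and
\[
 w(t,x)\le\max\Big\{0,\ \frac{D^2}{4S(t)}-\int_0^tr\Big\}.
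\]
Thus $w=0$ near $(3,x)$ if $D^2<4S(3)$. Also $H(\cdot,0)=r>0$ there.

Now consider the unperturbed solution. On $[0,1]$ it is nonnegative, and $u(1)\le e^{-2/\eps}e^{\eps\partial_x^2}u_0$. On $[1,2]$, the linear propagators are uniformly bounded on $L^\infty$. The propagator from time $1$ to time $2$ equals $e^{\eps\partial_x^2}$, because $\int b=0$. By Duhamel's formula and a continuity argument, $|u|\le Ce^{-2/\eps}$ on $[1,2]$ and
\[
 u(2)=e^{\eps\partial_x^2}u(1)+O(\eps^{-1}e^{-6/\eps}).
\]
For $t\ge2$ we have $b=0$, so $|u|$ is a subsolution of the linearized equation. Therefore
\[
 |u(t,x)|\le C\exp\Big\{\frac1\eps\Big(\int_0^tr-\frac{D^2}{4t}\Big)\Big\}+\frac C\eps\exp\Big\{\frac1\eps\Big(\int_2^tr-6\Big)\Big\}.
\]
This is exponentially small near $(3,x)$ if $D^2>12$. We take $O$ to be a small neighborhood of a point $(3,x)$ with $12<D^2<4S(3)$.
\end{proof}

\section{The fastest wave is always present}\label{s.growth}

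\subsection{Microscopic variables and standard estimates}

Given a base point $z_0$, write $z=z_0+\eps(s,y)$ and denote $u^\eps$ in these variables by $u$. Then
\[
 u_s=\cP u+N(u),\qquad \cP=\sum_{|\alpha|\le2m}a_\alpha(s,y)\nabla^\alpha,
\]
where $a_0$ includes $\sigma_\eps\eta$ and we suppress the dependence of $N$ on $z$. The coefficients are bounded and their derivatives are $O(\eps)$, uniformly in $z_0$ and $\omega$.

We use two classical facts, whose constants are uniform in the same way. First, by \cite[Chapter 9]{Friedman} (see also \cite{Eidelman}), the fundamental matrix $\Phi$ of $\partial_s-\cP$ satisfies
\begin{equation}\label{e.gauss}
 |\nabla_y^\alpha\Phi(s,y;s',y')|\le\frac{C}{(s-s')^{(d+|\alpha|)/2m}}\exp\Big\{-c\Big(\frac{|y-y'|^{2m}}{s-s'}\Big)^{\frac1{2m-1}}\Big\}
\end{equation}
for $|\alpha|\le2m-1$ and $0<s-s'\le1$. Bounded solutions are unique and are given by Duhamel's formula.

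Second, suppose that $|V_s-\cP V|\le\Lambda|V|+\Lambda'$ in $(-1,1)\times B_1$. The interior estimates in parabolic Sobolev spaces \cite{Solonnikov} and the Sobolev embedding give
\begin{equation}\label{e.holder}
 \|V\|_{C^{1/2}([-\frac12,\frac12]\times B_{1/2})}\le C_\Lambda\big(\|V\|_{L^2((-1,1)\times B_1)}+\Lambda'\big).
\end{equation}
Apply this to $u$ minus its initial datum, extended by zero to $t<0$. By (A3) and (A4), we obtain
\begin{equation}\label{e.global}
 \|u\|_{C^{1/2}(\{t\ge0\})}\le C\qquad\text{in the variables }(s,y).
\end{equation}

\subsection{The main estimate}

\begin{proposition}\label{p.growth}
There is a constant $C_*>0$ with the following property. For each integer $R\ge1$ and all small $\eps$, there is an event $\cG_{\eps,R}$, of probability at least $1-e^{-T/4R}$, on which the following holds.

Let $z=(t,x)$ with $t\ge0$, and let $|z|,|p|,|\mu|\le R$. Suppose that $\rho=|u^\eps(z)|>0$, that $t\ge\eps$ or $\rho\ge\eps$, and that
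\begin{equation}\label{e.touch}
 |u^\eps(z+\eps(s,y))|\le2\rho\,e^{\mu s-p\cdot y}
 \qquad\text{for }|s|,|y|\le2T^2\text{ with }t+\eps s\ge0.
\end{equation}
Then:
\begin{enumerate}[(i)]
\item $H^\eps(z,p)-\mu<C_*$;
\item if, in addition, $|u^\eps|\le\ell^{-k}$ at the points in \eqref{e.touch}, then $H^\eps(z,p)-\mu<1/R$.
\end{enumerate}
\end{proposition}

Part (ii) is the sharp statement in the linear regime. Part (i) is cruder, but it requires no smallness. We use it to show that the nonlinear dynamics cannot destroy the solution.

We first work at a fixed cube. Let $j$ be the generation with $\eps^4/2<2^{-j}\le\eps^4$. Let $Q$ be a cube of this generation with $t_Q\ge0$, and let $|z_Q|,|p|,|\mu|\le R+1$. Use microscopic variables based at $z_Q$, and set
\[
 \rho=|u(0,0)|,\qquad h=H^\eps(z_Q,p),\qquad\cC=[0,T]\times B_{T^2}.
\]
We say that $u$ is \emph{stalled} at $(Q,p,\mu)$ if $\rho>0$,
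\begin{equation}\label{e.stalled}
 |u-u(0,0)|\le\frac{\rho}{4\sqrt n}\ \text{ in }Q,
 \qquad
 |u|\le3\rho\,e^{\mu s-p\cdot y}\ \text{ in }\cC,
\end{equation}
and at least one of the following holds:
\begin{align}
 &h-\mu\ge C_0+1\quad\text{and}\quad\rho\le\rho_0,\label{e.caseA}\\
 &h-\mu\ge\tfrac1{2R}\quad\text{and}\quad|u|\le\ell^{-k}\ \text{ in }\cC.\label{e.caseB}
\end{align}
The positive constants $C_0$ and $\rho_0$ are fixed in the proof below and do not depend on $R$. The event that $u$ is stalled is measurable, because $u$ depends continuously on $\omega$, locally uniformly in $z$, for the product topology.

\begin{lemma}\label{l.stalled}
If $\eps$ is small, depending on $R$, then $u$ is stalled at $(Q,p,\mu)$ with probability at most $e^{-T/3R}$.
\end{lemma}

The proof uses a bound on the frozen semigroup, which we prove in Section~\ref{s.technical}. Let $B(\zeta)=A(z_Q,\zeta)+\sigma_\eps\eta(z_Q)$.

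\begin{lemma}\label{l.kernel}
Let $\cK(s)$ be the convolution kernel of $e^{s(B(\nabla-p)-h)}$. For $|\alpha|\le2m-1$ and $s>0$,
\[
 \|\nabla^\alpha\cK(s)\|_{L^1}\le C_R\min\{1,s\}^{-|\alpha|/2m}(1+s)^{n(d+1)}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l.stalled}]
Constants may depend on $R$ unless we say otherwise.

\medskip\noindent\textbf{Step one: reduction to two solutions.}
Since $\chi_Q$ vanishes for $t\le t_Q$, none of $u(0,0)$, $B$ and $h$ depends on $\omega_Q$. Condition on all the other matrices. By the definition of $h$, there are $\zeta=\ii\xi-p$ with $|\zeta|\le C$, a number $\lambda$ with $|\lambda|\le C$, and a unit vector $\be\in\C^n$ such that
\begin{equation}\label{e.eigen}
 \be^*B(\zeta)=\lambda\be^*\qquad\text{and}\qquad\Re\lambda=h.
\end{equation}
Choose indices $i,l$ with $|\be_i|\ge n^{-1/2}$ and $|u_l(0,0)|\ge\rho n^{-1/2}$. Condition also on all entries of $\omega_Q$ except the entry $(i,l)$.

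Suppose that two values of this entry, differing by $\delta\neq0$, give stalled solutions $u$ and $u'$. It suffices to prove that $|\delta|\le e^{-T/3R}$. Condition \eqref{e.caseA} does not involve $\omega_Q$. Hence either it holds, or both solutions satisfy \eqref{e.caseB}.

Let $\cP$ be the operator for $u$. The difference $Z=u'-u$ vanishes for $s\le0$ and solves
\begin{equation}\label{e.Z}
 Z_s=\cP Z+g+f,\qquad g=N(u')-N(u).
\end{equation}
The source $f$ has a single nonzero component, $f_i=\delta\sigma_\eps2^{-j^2}\chi_Qu'_l$. Let $F$ be its $L^1$ norm in $(s,y)$.

\medskip\noindent\textbf{Step two: rough bounds.}
By (A2) and (A4), $|g|\le2MC_M|Z|$. We may thus view \eqref{e.Z} as a linear equation with a bounded potential and solve it by iteration. By \eqref{e.gauss}, for each $\Lambda\ge0$,
\begin{equation}\label{e.rough}
 \int e^{\Lambda|y|}|Z(s,y)|\,dy\le C_\Lambda e^{C_\Lambda s}F.
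\end{equation}
The constant for $\Lambda=0$ is our $C_0$; it does not depend on $R$.

Extend $Z$, $g$ and $f$ by zero to $s<0$. Duhamel's formula for the function $s'\mapsto(1-s+s')Z(s')$ gives
\[
 Z(s)=\int_{s-1}^s\Phi(s,s')\big[Z(s')+(1-s+s')(g+f)(s')\big]\,ds'.
\]
By \eqref{e.gauss} with $|\alpha|=1$, it follows that, for any Lipschitz function $\vartheta(s,y)$,
\begin{equation}\label{e.grad}
 \int_0^T\!\!\int e^\vartheta|\nabla Z|\le C\int_0^T\!\!\int e^\vartheta(|Z|+|f|),
\end{equation}
where $C$ depends only on the Lipschitz constant of $\vartheta$.

If $|y|\ge T^2$ and $0\le s\le T$, then $e^{p\cdot y-hs}\le e^{CT-T^2}e^{(R+2)|y|}$. Since $T=\ell^3$, we deduce from \eqref{e.rough} and \eqref{e.grad} that
\begin{equation}\label{e.far}
 \int_0^T\!\!\int_{|y|\ge T^2}e^{p\cdot y-hs}(|Z|+|\nabla Z|)+\int_{|y|\ge T^2}e^{p\cdot y-hT}|Z(T,y)|\le\eps F.
\end{equation}

\medskip\noindent\textbf{Step three: freezing the coefficients.}
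Define
\[
 \|V\|_*=\int_0^T\!\!\int e^{p\cdot y-hs}|V(s,y)|\,dy\,ds,
\]
and note that $\|f\|_*\le2F$. By the Leibniz rule, we may write
\begin{equation}\label{e.frozen}
 Z_s-B(\nabla)Z=f+g+\sum_{|\alpha|\le2m-1}\nabla^\alpha E_\alpha.
\end{equation}
Each $E_\alpha$ is a linear combination of $Z$ and $\nabla Z$. Its coefficients are built from the differences between the coefficients of $\cP$ and their values at $(0,0)$, and from the derivatives of these differences. They are therefore bounded everywhere and $O(\eps T^2)$ in $\cC$. By \eqref{e.grad} and \eqref{e.far},
\begin{equation}\label{e.E}
 \|E_\alpha\|_*\le C\eps T^2(\|Z\|_*+F).
\end{equation}

Next we estimate $g$. Under \eqref{e.caseB}, (A2) and \eqref{e.far} give
\begin{equation}\label{e.gB}
 \|g\|_*\le C\ell^{-k}\|Z\|_*+C\eps F.
\end{equation}
Under \eqref{e.caseA}, we use \eqref{e.stalled} to find $e^{p\cdot y-hs}|g|\le6C_M\rho_0e^{-(C_0+1)s}|Z|$ in $\cC$. Set $\rho_0=(48\sqrt n\,C_MC_0)^{-1}$. Then \eqref{e.rough} with $\Lambda=0$, together with \eqref{e.far}, gives
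\begin{equation}\label{e.gA}
 \|g\|_*\le\frac{F}{8\sqrt n}+C\eps F.
\end{equation}

Multiply \eqref{e.frozen} by $e^{p\cdot y-hs}$, which turns $\nabla$ into $\nabla-p$. Apply Duhamel's formula with the kernel $\cK$. By Lemma~\ref{l.kernel} and Young's inequality,
\[
 \|Z\|_*\le CT^{n(d+1)+1}\Big(F+\|g\|_*+\sum_\alpha\|E_\alpha\|_*\Big).
\]
The left side is finite by \eqref{e.rough}. Our choice of $k$ gives $T^{n(d+1)+1}\ell^{-k}=\ell^{-1}$, so the terms involving $\|Z\|_*$ on the right can be absorbed. Hence $\|Z\|_*\le CT^{n(d+1)+1}F$. Returning to \eqref{e.E}--\eqref{e.gA}, we find in both cases that
\begin{equation}\label{e.errors}
 \sum_\alpha\|E_\alpha\|_*=o(1)F
 \qquad\text{and}\qquad
 \|g\|_*\le\Big(\frac1{8\sqrt n}+o(1)\Big)F.
\end{equation}

\medskip\noindent\textbf{Step four: testing against the fastest wave.}
Multiply \eqref{e.frozen} by $e^{-\lambda s-\zeta\cdot y}\be^*$ and integrate. By \eqref{e.eigen},
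\[
 I:=\int e^{-\lambda T-\zeta\cdot y}\,\be^*Z(T,y)\,dy
 =\int_0^T\!\!\int e^{-\lambda s-\zeta\cdot y}\,\be^*\Big(f+g+\sum_\alpha\zeta^\alpha E_\alpha\Big).
\]
Note that $|e^{-\lambda s-\zeta\cdot y}|=e^{p\cdot y-hs}$.

In microscopic variables, $Q$ has side between $\eps^3/2$ and $\eps^3$. On $Q$ we thus have $e^{-\lambda s-\zeta\cdot y}=1+o(1)$. By \eqref{e.stalled}, we also have $|u_l'-u_l(0,0)|\le|u_l(0,0)|/4$ there. Let $F_0=|\delta|\sigma_\eps2^{-j^2}|u_l(0,0)|\iint\chi_Q$. Then $\frac34F_0\le F\le\frac54F_0$, and the contribution of $f$ to $I$ has modulus at least
\[
 |\be_i|\big(\tfrac34-o(1)\big)F_0\ge\frac{F}{2\sqrt n}.
\]
With \eqref{e.errors}, this yields $|I|\ge F/(4\sqrt n)$.

On the other hand, both solutions are stalled, and $h-\mu\ge1/(2R)$ in both cases. By \eqref{e.stalled} and \eqref{e.far},
\[
 |I|\le CT^{2d}\rho\,e^{-T/2R}+\eps F.
\]
Hence $F\le CT^{2d}\rho\,e^{-T/2R}$. Finally, \eqref{e.sigma} and $j=O(\ell)$ give $F\ge\frac34F_0\ge|\delta|\rho\,e^{-C\ell^2}$. Since $T=\ell^3$, we conclude that $|\delta|\le e^{-T/3R}$ for small $\eps$.
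\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.growth}]
Let $\cG_{\eps,R}$ be the event that $u$ is not stalled at any triple $(Q,p,\mu)$ as above with $(p,\mu)\in\eps\mathbb Z^{d+1}$. There are $O(\eps^{-5(d+1)})$ such triples, so the probability bound follows from Lemma~\ref{l.stalled}. Suppose that the hypotheses hold at $z$ but that (i) or (ii) fails. We produce a stalled triple.

We first fix $C_*\ge C_0+2$ so that the failure of (i) implies $\rho\le\rho_0/2$. Let $\Lambda>1$ be large. By Lemma~\ref{l.H}, if $C_*$ is large depending on $\Lambda$, then $H^\eps(z,p)-\mu\ge C_*$ forces $|p|\ge\Lambda$ or $\mu\le-\Lambda$. Take $(s,y)=(0,2p/|p|^2)$ in the first case and $(s,y)=(2/|\mu|,0)$ in the second. At this point, \eqref{e.touch} gives $|u|\le\rho/2$. Hence $\rho\le C\Lambda^{-1/2}$ by \eqref{e.global}. This fixes $\Lambda$, and then $C_*$, independently of $R$.

Next, let $Q$ be a cube of generation $j$ with $t_Q\ge t$ and $|z_Q-z|\le C\eps^4$. We claim that $|u^\eps-u^\eps(z)|\le C_R\eps^{1/2}\rho$ in $Q$. If $t\ge\eps$, this follows from \eqref{e.holder} and \eqref{e.touch}. If $\rho\ge\eps$, it follows from \eqref{e.global}. In particular, $|u^\eps(z_Q)|=(1+o(1))\rho$.

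Let $(p',\mu')$ be a nearest point of $\eps\mathbb Z^{d+1}$ to $(p,\mu)$. Replacing $(z,p,\mu)$ by $(z_Q,p',\mu')$ changes the exponent in \eqref{e.touch} by $O(\eps T^2)$, and it changes $H^\eps-\mu$ by $o(1)$. Thus \eqref{e.stalled} holds for $(Q,p',\mu')$. So does \eqref{e.caseA} if (i) fails, and so does \eqref{e.caseB} if (ii) fails. This cannot happen on $\cG_{\eps,R}$.
\end{proof}

\section{The half-relaxed limit and the lower bound}\label{s.lower}

Fix an admissible sequence. By the Borel-Cantelli lemma, almost every $\omega$ has the following property: for each $R$, it belongs to $\cG_{\eps,R}$ for all small $\eps$ in the sequence. Fix such an $\omega$ and an \emph{arbitrary subsequence}. Along it, define
\begin{equation}\label{e.relaxed}
 w_*(z)=\liminf_{\eps\to0,\ z'\to z}\big(-\eps\log|u^\eps(z')|\big).
\end{equation}
This function is lower semicontinuous and takes values in $[0,\infty]$, by (A4). The goal of this section is the following.

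\begin{proposition}\label{p.lower}
We have $w_*\le w$ in $(0,\infty)\times\R^d$.
\end{proposition}

\subsection{Test functions}

\begin{lemma}\label{l.test}
Let $\varphi$ be $C^2$, and let $w_*-\varphi$ have a finite local minimum at $z_0$, with $t_0>0$. Then
\[
 \varphi_t(z_0)+H(z_0,\nabla\varphi(z_0))\le C_*.
\]
The same holds with $0$ in place of $C_*$ if $|u^\eps|\le\ell^{-k}$ in a fixed neighborhood of $z_0$ for all small $\eps$. In particular, this is the case if $w_*(z_0)>0$.
\end{lemma}

\begin{proof}
Subtracting $|z-z_0|^2$ from $\varphi$, we may assume that the minimum is strict. Along a further subsequence, $|u^\eps|e^{\varphi/\eps}$ then attains a positive maximum, over a fixed closed ball around $z_0$, at points $z_\eps\to z_0$. Since $\eps T^4\to0$, Taylor's formula gives \eqref{e.touch} at $z_\eps$, with $\mu=-\varphi_t(z_\eps)$ and $p=\nabla\varphi(z_\eps)$. Apply Proposition~\ref{p.growth}, let $\eps\to0$, and then let $R\to\infty$.
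\end{proof}

Note that this is the \emph{sub}solution inequality, at a point where $\varphi$ touches from \emph{below}. Next, we show that the solution survives the initial layer.

\begin{lemma}\label{l.initial}
For each $x_0\in G$, there are $z_i=(t_i,x_i)\to(0,x_0)$ with $t_i>0$ and $w_*(z_i)\to0$.
\end{lemma}

\begin{proof}
By a diagonal argument, we may assume that $x_0$ is in the dense set from (A3). Thus $|u_0^\eps(x_\eps)|\ge c_0>0$ with $x_\eps\to x_0$. Fix $\Lambda>0$ such that $\Lambda+H^\eps\ge C_*$ everywhere, and fix $\tau>0$. Let $z_\eps=(t_\eps,x'_\eps)$ maximize
\[
 |u^\eps(t,x)|\exp\big\{(\Lambda t-|x-x_\eps|^2)/\eps\big\}
 \qquad\text{over }[0,\tau]\times\R^d.
\]
The maximum is at least $c_0$. Hence
\[
 |x'_\eps-x_\eps|^2\le\Lambda\tau+o(1)
 \qquad\text{and}\qquad
 |u^\eps(z_\eps)|\ge c_0e^{-\Lambda t_\eps/\eps}.
\]
In particular, $t_\eps\ge\eps$ or $|u^\eps(z_\eps)|\ge\eps$.

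If $t_\eps\le\tau/2$, then \eqref{e.touch} holds at $z_\eps$ with $\mu=-\Lambda$ and $p=-2(x_\eps'-x_\eps)$. This contradicts Proposition~\ref{p.growth}.(i). Thus any limit point $(t,x)$ of $z_\eps$ satisfies $t\in[\tau/2,\tau]$, $|x-x_0|^2\le\Lambda\tau$ and $w_*(t,x)\le\Lambda\tau$. Now let $\tau\to0$.
\end{proof}

\subsection{From test functions to paths}

\begin{lemma}\label{l.segment}
Let $0<t_1<t_2$, and let $\gamma$ be affine with velocity $v$. Then
\[
 w_*(t_2,\gamma(t_2))\le w_*(t_1,\gamma(t_1))+\int_{t_1}^{t_2}\big(L(t,\gamma(t),v)+C_*\big)\,dt.
\]
If $w_*(t,\gamma(t))>0$ for all $t\in[t_1,t_2]$, then $C_*$ may be replaced by $0$.
\end{lemma}

\begin{proof}
Let $\kappa=C_*$ in the first case and $\kappa=0$ in the second. Fix $t_0\in(0,t_1)$. If the inequality fails, there is a smooth function $W$ on $[t_0,t_2]$ with
\[
 W'>L(t,\gamma(t),v)+\kappa,\qquad W(t_1)=w_*(t_1,\gamma(t_1)),\qquad W(t_2)<w_*(t_2,\gamma(t_2)).
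\]
For large $\Lambda$, let $z_\Lambda=(t_\Lambda,x_\Lambda)$ minimize $w_*-\varphi$ over $[t_0,t_2]\times\R^d$, where
\[
 \varphi(t,x)=W(t)-\Lambda|x-\gamma(t)|^2-\Lambda(t_1-t)_+^3.
\]
The minimum is at most $0$, which is the value at $(t_1,\gamma(t_1))$. Since $w_*\ge0$, the points $z_\Lambda$ approach the segment $\{(t,\gamma(t)):t_1\le t\le t_2\}$ as $\Lambda\to\infty$. Also $w_*(z_\Lambda)\le W(t_\Lambda)$. By lower semicontinuity, for large $\Lambda$ we have $t_0<t_\Lambda<t_2$ and, in the second case, $w_*(z_\Lambda)>0$.

Lemma~\ref{l.test} and the definition of $L$ now give, at $z_\Lambda$,
\[
 \kappa\ge\varphi_t+H(z_\Lambda,\nabla\varphi)\ge\varphi_t+v\cdot\nabla\varphi-L(z_\Lambda,v)\ge W'(t_\Lambda)-L(z_\Lambda,v).
\]
Since $L$ is continuous, this contradicts the choice of $W$ for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.lower}]
By Lemma~\ref{l.H}, the cost in \eqref{e.w} is continuous on $W^{1,q}$. It therefore suffices to bound $w_*(t,x)$ by the cost of a piecewise affine path $\gamma$. Take $z_i$ from Lemma~\ref{l.initial} with $x_0=\gamma(0)$. For $s\in[t_i,t]$, set
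\[
 \gamma_i(s)=\gamma(s)+\frac{t-s}{t-t_i}\,(x_i-\gamma(t_i))
 \qquad\text{and}\qquad
 Y(s)=w_*(s,\gamma_i(s)).
\]

If $Y>0$ on $[t_i,t]$, then Lemma~\ref{l.segment} gives $Y(t)\le w_*(z_i)+\int_{t_i}^tL$, where $L$ is evaluated along $\gamma_i$. Otherwise, $Y$ has a last zero $\tau$, by lower semicontinuity. If $\tau<t$, the first part of Lemma~\ref{l.segment} gives $Y(\tau+\delta)\le C\delta$, and the second part applies on $[\tau+\delta,t]$. Letting $\delta\to0$, we find $Y(t)\le\int_\tau^tL$. This is also true if $\tau=t$.

In all cases,
\[
 w_*(t,x)\le w_*(z_i)+\max_{t_i\le\tau\le t}\int_\tau^tL(s,\gamma_i(s),\dot\gamma_i(s))\,ds.
\]
We conclude by letting $i\to\infty$.
\end{proof}

\section{The upper bound and the proofs of the theorems}\label{s.upper}

\subsection{A weighted energy estimate}

This step is deterministic. It uses the following form of G\aa rding's inequality, whose proof we recall in Section~\ref{s.technical}.

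\begin{lemma}\label{l.garding}
Let $\psi$ be smooth, with all derivatives of positive order bounded, and let $\kappa>0$. For small $\eps$, each $t$, and all $V\in H^{2m}(\R^d)$,
\[
 \Re\int\big\langle e^{\psi/\eps}\big(A(z,\eps\nabla)+\sigma_\eps\eta\big)(e^{-\psi/\eps}V),V\big\rangle\,dx\le\int\big(\hat H(z,\nabla\psi)+\kappa\big)|V|^2\,dx.
\]
\end{lemma}

\begin{proposition}\label{p.upper}
Assume \eqref{e.KPP}. For every $\omega$ and every sequence $\eps\to0$, the limit \eqref{e.relaxed} satisfies $w_*\ge\hat w$ in $(0,\infty)\times\R^d$.
\end{proposition}

\begin{proof}
Fix a time horizon $t_*$ and a small $\kappa>0$.

\medskip\noindent\textbf{Step one: a regularized value function.}
Let $L_\kappa=\hat L-\kappa(1+|v|^q)$, so that $L_\kappa\ge c|v|^q-C$ uniformly in small $\kappa$. Let $g_\kappa=\kappa^{-1}\min\{1,\dist(\cdot,G)\}$. Define
\[
 U_\kappa(t,x)=\inf_{\gamma(t)=x}\max\Big\{g_\kappa(\gamma(0))+\int_0^tL_\kappa,\ \max_{0\le\tau\le t}\int_\tau^tL_\kappa\Big\},
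\]
where $L_\kappa$ is evaluated along $\gamma$ and $\gamma(0)$ is free. Then $U_\kappa(0,\cdot)=g_\kappa$ and $0\le U_\kappa\le\kappa^{-1}+Ct$. For $t\le t_*+1$, nearly optimal paths satisfy $\int|\dot\gamma|^q\le C_\kappa$.

We claim that $U_\kappa$ is uniformly continuous on $[0,t_*+1]\times\R^d$. Translating paths and using Lemma~\ref{l.H}.(iii), we see that it is Lipschitz in $x$. Extending a path by a constant gives $U_\kappa(t,x)\le U_\kappa(t-\delta,x)+C\delta$. Conversely, restricting a nearly optimal path to $[0,t-\delta]$ raises its cost by at most $C\delta$ and moves its endpoint by at most $C_\kappa\delta^{1/2m}$. This proves the claim.

Next, fix $v$ and extend paths by a segment of velocity $v$. This gives
\[
 U_\kappa(z+\delta(1,v))\le\max\Big\{U_\kappa(z)+\int_0^\delta L_\kappa(z+s(1,v),v)\,ds,\ C_v\delta\Big\}.
\]
Hence, in the sense of distributions,
\begin{equation}\label{e.dpp}
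 \partial_tU_\kappa+v\cdot\nabla U_\kappa\le L_\kappa(\cdot,v)\qquad\text{in }\{U_\kappa>0\}.
\end{equation}

\medskip\noindent\textbf{Step two: the weight.}
Let $\varphi$ be a mollification of $U_\kappa$ that uses only later times. If its scale is small enough, then $|\varphi-U_\kappa|\le\kappa$ on $[0,t_*]\times\R^d$. Moreover, at points where $\varphi>3\kappa$, only positive values of $U_\kappa$ are averaged. At such points, \eqref{e.dpp} and Lemma~\ref{l.H}.(iii) give
\[
 \varphi_t+v\cdot\nabla\varphi\le\hat L(z,v)-\kappa/2\qquad\text{for all }v.
\]
Since $\hat H$ is convex, this means that $\varphi_t+\hat H(z,\nabla\varphi)\le-\kappa/2$.

All derivatives of $\varphi$ are bounded. We may thus choose $\delta\in(0,\kappa)$ such that $\psi=\varphi-\delta\langle x\rangle$ satisfies
\[
 \psi_t+\hat H(z,\nabla\psi)\le-\kappa/4\qquad\text{in }\{\varphi>3\kappa\}.
\]

\medskip\noindent\textbf{Step three: the energy estimate.}
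Let $E(t)=\int e^{2\psi/\eps}|u^\eps|^2\,dx$. By \eqref{e.KPP}, Lemma~\ref{l.garding} and (A4),
\[
 \frac\eps2E'\le\int\Big(\psi_t+\hat H(z,\nabla\psi)+\frac\kappa4\Big)e^{2\psi/\eps}|u^\eps|^2\,dx
 \le C_\kappa\int_{\{\varphi\le3\kappa\}}e^{2\psi/\eps}\,dx\le C_\kappa e^{6\kappa/\eps}.
\]
For small $\eps$, we have $\varphi(0,\cdot)\le3\kappa$ on the support of $u_0^\eps$. Hence $E\le C_\kappa\eps^{-1}e^{6\kappa/\eps}$ on $[0,t_*]$. The estimate \eqref{e.holder}, with $\Lambda'=0$, turns this into a pointwise bound at the cost of a power of $\eps$. Therefore, for $0<t<t_*$,
\begin{equation}\label{e.wU}
 w_*\ge\psi-3\kappa\ge U_\kappa-4\kappa-\kappa\langle x\rangle.
\end{equation}

\medskip\noindent\textbf{Step four: removing the regularization.}
Suppose that $w_*(t,x)<\infty$. By \eqref{e.wU}, nearly optimal paths $\gamma_\kappa$ for $U_\kappa(t,x)$ are bounded in $W^{1,q}$ uniformly in $\kappa$, and $\dist(\gamma_\kappa(0),G)\le C\kappa$. Along a subsequence, they converge weakly to a path $\gamma$ with $\gamma(0)\in G$ and $\gamma(t)=x$. Since $\hat L$ is continuous, bounded below and convex in $v$, each integral $\int_\tau^t\hat L$ is weakly lower semicontinuous. Thus
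\[
 \hat w(t,x)\le\liminf_{\kappa\to0}U_\kappa(t,x)\le w_*(t,x).\qedhere
\]
\end{proof}

\subsection{The proofs of Theorems~\ref{t.scalar} and~\ref{t.system}}

\begin{proof}
Fix $\omega$ as in Section~\ref{s.lower}. If \eqref{e.lower} fails, then $w_*\ge\inf_Ow+\delta$ on $O$, for some $\delta>0$ and some subsequence. This contradicts Proposition~\ref{p.lower}.

If Theorem~\ref{t.scalar}.(iii) fails, then $|u^\eps|\le\ell^{-k}$ on $O$ along a subsequence. By Proposition~\ref{p.lower}, the corresponding limit satisfies $w_*(z_0)=0$, so $z_0$ is a minimum point of $w_*$. Lemma~\ref{l.test} with $\varphi=0$ gives $H(z_0,0)\le0$, a contradiction.

Now assume \eqref{e.KPP}. By compactness and Proposition~\ref{p.upper},
\[
 \limsup_{\eps\to0}\eps\log\sup_K|u^\eps|\le-\inf_Kw_*\le-\inf_K\hat w.
\]
Finally, if $H=\hat H$, then $w=\hat w=w_*$ for $t>0$. In particular, $w$ is lower semicontinuous, and Theorem~\ref{t.scalar}.(ii) follows from \eqref{e.upper}. This proves Theorem~\ref{t.system}, of which Theorem~\ref{t.scalar} is the case $n=1$.
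\end{proof}

\section{Proofs of technical lemmas}\label{s.technical}

\subsection{The Hamiltonians: Lemma~\ref{l.H}}

\begin{proof}
By (A1) and Young's inequality, the Hermitian part of the symbol at $\ii\xi-p$ is at most
\begin{equation}\label{e.coercive}
 -c|\xi|^{2m}+C(1+|p|^{2m}).
\end{equation}
This also bounds the real parts of the eigenvalues. At $\xi=0$, the symbol has norm at most $C(1+|p|^{2m})$. The upper bounds and the location of the maxima follow. The continuity statements then follow from the continuity of eigenvalues on compact sets of matrices.

For the lower bound, let $P(\zeta)=\sum_{|\alpha|=2m}\tr A_\alpha(z)\zeta^\alpha$. By (A1) and homogeneity, $|P(p)|\ge c|p|^{2m}$. We claim that there is $\theta\in\C$ with $\Re\theta=-1$, $|\theta|\le\sqrt2$ and $\Re P(\theta p)\ge c|p|^{2m}$. If $m=1$, take $\theta=-1$, since $P(-p)=-P(\ii p)$. If $m\ge2$, the argument of $\theta^{2m}$ takes every value as $\theta$ ranges over this segment, so we can make $\theta^{2m}P(p)$ nonnegative. Now $\theta p$ has the form $\ii\xi-p$, and the largest real part of an eigenvalue is at least $1/n$ times the real part of the trace. This proves (i).

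For (ii), fix $\xi$, $p_0$, $p_1$ and a unit vector $\be$. The function
\[
 \theta\mapsto\Re\big\langle\big(A(z,\ii\xi-p_0-\theta(p_1-p_0))+\sigma\eta(z)\big)\be,\be\big\rangle
\]
is a harmonic polynomial on $\C$. It is at most $\hat H(z,p_0)$ on $\{\Re\theta=0\}$ and at most $\hat H(z,p_1)$ on $\{\Re\theta=1\}$. By the Phragm\'en-Lindel\"of principle, it is at most $(1-\theta)\hat H(z,p_0)+\theta\hat H(z,p_1)$ for $\theta\in[0,1]$. Taking the supremum over $\xi$ and $\be$ gives convexity.

For (iii), continuity and the growth bounds follow from (i). The top eigenvalue of a Hermitian matrix is a Lipschitz function of the matrix, so $|\hat H(z,p)-\hat H(z',p)|\le C|z-z'|(1+|p|^{2m})$. The maximum defining $\hat L$ is attained where $|p|^{2m}\le C(1+|v|^q)$. The last inequality follows.
\end{proof}

\subsection{The frozen semigroup: Lemma~\ref{l.kernel}}

\begin{proof}
For $s\le1$, this is \eqref{e.gauss} for an operator with constant coefficients. For $s\ge1$, we use that the Fourier transform of $\cK(s)$ is $e^{sb(\xi)}$, where $b(\xi)=B(\ii\xi-p)-h$. The following bounds hold for all $s\ge0$.

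For $|\xi|\ge C_R$, \eqref{e.coercive} gives $\|e^{sb(\xi)}\|\le e^{-cs|\xi|^{2m}}$. For $|\xi|\le C_R$, the eigenvalues of $b(\xi)$ have nonpositive real part, by the definition of $h$. In a Schur basis, $b(\xi)$ is the sum of a diagonal matrix and a bounded, strictly triangular one. The Duhamel series in the latter terminates, so $\|e^{sb(\xi)}\|\le C_R(1+s)^{n-1}$.

By the identity $\partial_\xi e^{sb}=\int_0^se^{(s-s')b}(\partial_\xi b)e^{s'b}\,ds'$, each derivative in $\xi$ multiplies these bounds by at most $C_R(1+s)^n\langle\xi\rangle^{2m}$. Hence, for $s\ge1$,
\[
 \|\nabla^\alpha\cK(s)\|_{L^1}\le C\|\xi^\alpha e^{sb(\xi)}\|_{H^d}\le C_R(1+s)^{n(d+1)}.\qedhere
\]
\end{proof}

\subsection{G\aa rding's inequality: Lemma~\ref{l.garding}}

\begin{proof}
The conjugation replaces $\eps\nabla$ by $\eps\nabla-\nabla\psi$. Consider the Hermitian part of
\[
 A(z,\ii\xi-\nabla\psi(z))+\sigma\eta(z)-\hat H(z,\nabla\psi(z))-\kappa.
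\]
It is at most $-\kappa$ by the definition of $\hat H$, and at most $-c|\xi|^{2m}+C$ by \eqref{e.coercive}. Taking a convex combination, we see that it is at most $-c_\kappa\langle\xi\rangle^{2m}$.

Take a smooth partition of unity $\sum\theta_i^2=1$ on the scale $\sqrt\eps$. Freeze the coefficients on the support of each $\theta_i$, and apply Plancherel's theorem to $\theta_iV$. The frozen terms contribute at most $-c_\kappa'\sum_{|\alpha|\le m}\|(\eps\nabla)^\alpha V\|_2^2$. After $m$ integrations by parts, the errors from freezing, from commutators, and from $\sigma_\eps-\sigma$ are bounded by $C(\sqrt\eps+|\sigma_\eps-\sigma|)$ times the same sum. They are absorbed for small $\eps$.
\end{proof}

\appendix
\section{Uniform bounds}\label{s.app}

The following standard argument verifies (A4). With $\nu=2$, it covers \eqref{e.SH} for $d\le3$ and \eqref{e.CGL} for $d\le2$.

\begin{lemma}
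Assume (A1)--(A3). Suppose that $\Re\langle N(z,u),u\rangle/|u|^2\to-\infty$ as $|u|\to\infty$, uniformly in $z$, and that $|N(z,u)|\le C(1+|u|)^{1+\nu}$. If $0<\nu<4m/d$, or if $m=n=1$ and $0<\nu\le4/d$, then (A4) holds.
\end{lemma}

\begin{proof}
We work in microscopic variables, on the maximal interval of existence. Let $\theta(y)=e^{-\langle y-y_0\rangle}$. The classical G\aa rding inequality and the assumption on $N$ give, with $r=2$,
\[
 \frac{d}{ds}\int\theta|u|^r\le C\int\theta|u|^r+r\int\theta|u|^{r-2}\Re\langle N(u),u\rangle\le C-\int\theta|u|^r.
\]
If $m=n=1$, the same holds for some $r>2$ close to $2$. Indeed, the additional term produced by integration by parts is at most $C(r-2)\int\theta|u|^{r-2}|\nabla u|^2$, and ellipticity absorbs it. In both cases, $u(s)$ is bounded in $L^r(B_1(y_0))$, uniformly in $s$ and $y_0$, for some $r$ with $\nu d<2mr$.

Let $M=1+\sup_{[0,s_1]\times\R^d}|u|$, and let $\tau=cM^{-\nu}$ with $c$ small. For $s\le s_1$, apply Duhamel's formula and \eqref{e.gauss} on $[\max\{0,s-\tau\},s]$. This gives
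\[
 \|u(s)\|_\infty\le C+C\tau^{-d/2mr}+C\tau M^{1+\nu}\le C+CM^{\nu d/2mr}+M/2.
\]
Since $\nu d<2mr$, it follows that $M$ is bounded independently of $s_1$, $\eps$ and $\omega$. In particular, the solution is global.
\end{proof}

\end{document}
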